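\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\wX}{\widetilde X}
\newcommand{\D}{\Delta^{\sharp}_{\chi}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Eigenfunction expansions for non-unitary twists}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Laplacian of a compact negatively curved manifold, twisted by a finite-dimensional semisimple representation of the fundamental group. On a hyperbolic manifold, the regularized determinant of this operator gives the twisted Selberg zeta function. We determine when its eigenfunctions, together with finitely many root vectors, form a basis of $L^2$. This happens if and only if the representation is unitarizable, or the manifold is locally symmetric and the representation extends to the isometry group up to a compact factor. In these cases there is a Riesz basis. In all other cases there is not even a uniformly minimal family of eigenfunctions of full density.
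\end{abstract}

\section{Introduction}

Let $X=\Gamma\backslash\wX$ be a closed connected Riemannian manifold of dimension $d\ge2$ and negative sectional curvature. Let $\chi\colon\Gamma\to\GL(V)$ be a complex representation of dimension $m$, and $E_\chi$ the associated flat bundle. Its sections are the $\chi$-equivariant maps $\wX\to V$. Applying the Laplacian of $\wX$ to each component defines the \emph{flat Laplacian} $\D$. This operator has discrete spectrum, and its root vectors span a dense subspace of $L^2(X,E_\chi)$ (\cite{Ma}, \cite{Mu}). In general it is not self-adjoint.

M\"uller \cite{Mu} proved a Selberg trace formula for $\D$ on locally symmetric spaces. For hyperbolic manifolds of odd dimension, Spilioti (\cite{Sp1}, \cite{Sp2}) deduced the meromorphic continuation and the functional equations of the twisted zeta functions. For the trivial representation of $\Spin(d-1)$, her determinant formula reads
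\begin{equation}\label{det}
Z(s;1,\chi)=e^{p(s)}\det\Big(\D-\tfrac{(d-1)^2}{4}+s^2\Big),
\end{equation}
with an explicit polynomial $p$. So, as for unitary twists, the zeros of the Selberg zeta function are given by the eigenvalues of a Laplacian.

These results rest on Lidskii's theorem, which involves only eigenvalues. They leave open whether the other half of Selberg's theory, the expansion in eigenfunctions, survives. The decompositions of Deitmar and Monheim (\cite{DM}, \cite{De}) are filtrations, and not direct sums. The position of the eigenvalues was studied by Anantharaman \cite{An}, following Sj\"ostrand \cite{Sj}, and by Naud and Spilioti \cite{NS}. See \cite{Po} for a recent survey.

There is one class of non-unitary twists to which harmonic analysis applies directly, namely the restrictions of representations of the ambient Lie group. These were used by Wotzke \cite{Wo} and Shen \cite{Sh} in work on Fried's conjecture. We show that, apart from unitary factors, they are the only semisimple twists with an eigenfunction expansion. Moreover, such an expansion for a single non-unitarizable semisimple twist forces the metric to be locally symmetric.

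Suppose that $\wX$ is a symmetric space. We call $\chi$ \emph{admissible} if its graph lies in a closed subgroup $\widehat G\subset\Isom(\wX)\times\GL(V)$ whose projection to $\Isom(\wX)$ has compact kernel and has an image containing the identity component.

A family $(e_j)$ of unit vectors is \emph{uniformly minimal} if the distance from $e_j$ to the span of the other vectors is bounded below by a positive constant. Every normalized Schauder basis has this property. Let $N(R)$ be the number of eigenvalues of $\D$ of modulus at most $R$, counted with algebraic multiplicity. A linearly independent family of eigenvectors, with eigenvalues $\mu_j$, has \emph{full density} if
\[
\limsup_{R\to\infty}\ \#\{j:|\mu_j|\le R\}/N(R)=1 .
\]
These notions do not depend on the Hermitian metric on $E_\chi$ used to define the $L^2$-norm.

\begin{theorem}\label{main}
Let $\chi$ be semisimple. The following are equivalent.
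\begin{itemize}
\item[(a)] $\chi$ is unitarizable, or $X$ is locally symmetric and $\chi$ is admissible.
\item[(b)] $L^2(X,E_\chi)$ has a Riesz basis of root vectors of $\D$, all but finitely many of which are eigenvectors.
\item[(c)] $L^2(X,E_\chi)$ has a Schauder basis of root vectors of $\D$ in which the eigenvectors have full density.
\item[(d)] $\D$ has a uniformly minimal family of eigenvectors of full density.
\end{itemize}
\end{theorem}

For the operator in \eqref{det} this gives the following. We write $P_\mu$ for the Riesz projection of an eigenvalue $\mu$.

\begin{corollary}\label{cor}
Let $X=\Gamma\backslash\mathbb H^d$ with $\Gamma\subset\Spin(d,1)$, and let $\chi$ be semisimple.
\begin{enumerate}
\item Suppose that $\chi$ is a direct sum of representations $\varrho|_\Gamma\otimes\upsilon$, with $\varrho$ a representation of $\Spin(d,1)$ and $\upsilon$ unitary. Then $\D$ is similar to the direct sum of a normal operator and a finite matrix.
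\item For any other $\chi$, either infinitely many eigenvalues have non-trivial Jordan blocks, or some $f\in L^2(X,E_\chi)$ has $\sup_\mu\|P_\mu f\|=\infty$.
\item $\D$ is similar to a self-adjoint operator if and only if $\chi$ is unitarizable.
\end{enumerate}
\end{corollary}

The second case contains, for example, every non-unitary character, however close it is to a unitary one.

The proof passes through the geodesic flow $\varphi_t$ on the unit sphere bundle $SX$. Let $\PP$ be the Liouville probability measure. For $v\in SX$, let $G_t(v)$ be the flat parallel transport in $E_\chi$ along the geodesic of $v$ up to time $t$. Let $s_1(t,v)\ge\dots\ge s_m(t,v)$ be its singular values. Since $\PP$ is ergodic, $t^{-1}\log s_i(t,v)$ converges almost everywhere to a constant $\lambda_i$. A family of functions $(F_t)_{t\ge0}$ on $SX$ is \emph{tight} if $\sup_t\PP\{|F_t|>K\}\to0$ as $K\to\infty$. We show that (d) makes the fluctuations around the Lyapunov exponents tight, and then prove the following.

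\begin{theorem}\label{dyn}
Let $\chi$ be semisimple. If $(\log s_i(t,\cdot)-\lambda_it)_{t\ge0}$ is tight for every $i$, then (a) holds.
\end{theorem}

We do not treat non-semisimple twists or bases with parentheses. Outside case (a), we obtain no information on the position of individual zeros of $Z(s;1,\chi)$.

Section 2 collects notation and standard estimates. In Section 3 we deduce tightness from (d). In Section 4 we show that tightness forces the Zariski closure of $\chi(\Gamma)$ to have real rank at most one. Section 5 completes the proof of Theorem \ref{dyn}. In Section 6 we construct the Riesz bases and prove Theorem \ref{main} and Corollary \ref{cor}.

\section{Preliminaries}

\subsection{The geodesic flow}

Fix $o\in\wX$. Put $|\gamma|=d(o,\gamma o)$, and let $l(\gamma)$ be the translation length of $\gamma$. For $p\in S\wX$, let $\pi p$ be its foot point and $p^\pm\in\partial\wX$ the ends of its geodesic. For $R\ge R_0:=3\operatorname{diam}X$ put
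\[
\mathcal O_R(\gamma)=\{v\in S\wX:\ d(\pi v,o)\le R,\ d(\pi\varphi_{|\gamma|}v,\gamma o)\le R\}.
\]
Let $w(\gamma)$ be the measure of $\mathcal O_{R_0}(\gamma)$ for the lift of $\PP$. By the volume lemma (\cite{BR}, \cite[Chapter 7]{PPS}), the measure of $\mathcal O_R(\gamma)$ is comparable, with constants depending on $R$, to the inverse of the unstable Jacobian along $[o,\gamma o]$. That Jacobian is H\"older continuous. Hence, for every $C$,
\begin{equation}\label{vol}
w(\gamma_1\gamma_2)\asymp_C w(\gamma_1)w(\gamma_2)\qquad\text{if }|\gamma_1\gamma_2|\ge|\gamma_1|+|\gamma_2|-C .
\end{equation}

Let $W^u(p)$, $W^s(p)$ be the strong unstable and stable leaves, with tangent spaces $E^u$, $E^s$ and with the metrics of the corresponding horospheres. Fix a small $\delta>0$. On the $\delta$-balls $W^u_\delta(p)$ and $W^s_\delta(p)$, we write $\log$ for the inverse of the exponential map of the leaf at $p$. Put
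\[
r_t=\sup\|D\varphi_{-t}|_{E^u}\|=\sup\|D\varphi_t|_{E^s}\|,\qquad \theta=-\lim_{t\to\infty}t^{-1}\log r_t>0 .
\]
By submultiplicativity, $e^{-\theta t}\le r_t\le C_\eps e^{-(\theta-\eps)t}$. The map $f_t=\log\circ\varphi_{-t}\circ\exp$, defined on the $\delta$-ball of $E^u(p)$, satisfies
\begin{equation}\label{Ck}
\|f_t\|_{C^k}\le C_{k,\eps}\,e^{-(\theta-\eps)t}.
\end{equation}
This is clear for $k=1$. For $k\ge2$, write $f_{n+1}=g_n\circ f_n$, where the $g_n$ have uniformly bounded derivatives. Then $D^kf_{n+1}-Dg_n\,D^kf_n$ consists of terms of degree at least two in the lower derivatives of $f_n$. By induction on $k$,
$\|D^kf_n\|\le C\sum_{j<n}r_{n-j-1}e^{-2(\theta-\eps)j}$, which gives \eqref{Ck}. The same bound holds for $\varphi_t$ on stable leaves.

Let $b_x$ be a Busemann function of $x\in\partial\wX$, and put $[x,y]=\min(b_x+b_y)$. The minimum is attained on the geodesic joining $x$ and $y$. The \emph{temporal distance} of $u\in W^u(p)$ and $v\in W^s(p)$ is
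\[
T(u,v)=[u^+,p^-]+[p^+,v^-]-[p^+,p^-]-[u^+,v^-].
\]
It is the time shift produced by passing through these four geodesics along strong stable and unstable leaves. Let $\omega\colon E^u\times E^s\to\R$ be the Wronskian of Jacobi fields. It is non-degenerate and invariant under the flow. The next estimate is known (see \cite[Appendix B]{Li}); we include a short proof.

\begin{lem}\label{temp}
There is $\alpha\in(0,1]$ such that, for $u,v$ within a small distance $r$ of $p$,
\[
T(u,v)=\omega(\log u,\log v)+O(r^{2+\alpha}),
\]
uniformly in $p$. The same holds on a negatively curved symmetric space.
\end{lem}

\begin{proof}
The four geodesics cross a fixed small disc through $\pi p$ orthogonal to $p$. So we may take the minima on this disc, in normal coordinates $z$. The Hessian $\mathcal H$ of $b_{p^+}+b_{p^-}$ at $0$ is positive definite on $p^\perp$, and $\omega(e,e')=\langle\mathcal H\,d\pi e,d\pi e'\rangle$.

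The Hessian of a Busemann function is a bounded H\"older function of its gradient. Normalize the four Busemann functions to vanish at $0$. Then for $|z|=O(r)$, up to errors $O(r^{2+\alpha})$ with gradient $O(r^{1+\alpha})$,
\[
b_{p^+}+b_{p^-}=\tfrac12\langle\mathcal Hz,z\rangle,\qquad b_{u^+}-b_{p^+}=\langle a_1,z\rangle,\qquad b_{v^-}-b_{p^-}=\langle a_2,z\rangle .
\]
Since $b_{u^+}+b_{p^-}$ is critical at $\pi u$, we have $a_1=-\mathcal H\,d\pi\log u+O(r^{1+\alpha})$. Likewise $a_2=-\mathcal H\,d\pi\log v+O(r^{1+\alpha})$. By uniform convexity, all four minima are attained at $|z|=O(r)$. Minimizing the quadratic polynomials gives $T(u,v)=\langle\mathcal H^{-1}a_1,a_2\rangle+O(r^{2+\alpha})$.
\end{proof}

\subsection{The flat Laplacian}

Fix a Hermitian metric on $E_\chi$. Write the flat connection as $\nabla^0+\Theta$, where $\nabla^0$ is unitary and $\Theta$ is a one-form with values in Hermitian endomorphisms. Let $\Delta_0$ be the Bochner Laplacian of $\nabla^0$. Then $\D-\Delta_0$ has order one and principal symbol $-2i\Theta(\xi)$. Both operators obey the same Weyl law (\cite[Lemma 2.2]{Mu}):
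\begin{equation}\label{weyl}
N(R)\sim m\,c_XR^{d/2}.
\end{equation}
For a large constant $c$, the square roots $Q=(\D+c)^{1/2}$ and $Q_0=(\Delta_0+c)^{1/2}$ are classical pseudodifferential operators \cite{Se}. Their difference $B=Q-Q_0$ has order zero, and its principal symbol at $v\in SX$ is $-i\Theta(v)$. Hence $U(t)=e^{-itQ}$ is a group of bounded operators. An eigenvector of $\D$ with eigenvalue $\mu$ is an eigenvector of $Q$ with eigenvalue $q=(\mu+c)^{1/2}$, and $|\operatorname{Im}q|\le\|B\|$.

\subsection{Admissible representations}\label{adm}

Let $\chi$ be admissible, and let $L$ be the compact kernel of $\widehat G\to\Isom(\wX)$. The Lie algebra of $\Isom(\wX)$ is simple and non-compact. By Levi's theorem it lifts to a subalgebra $\mathfrak g$ of the Lie algebra of $\widehat G$. This subalgebra centralizes $L$, because the identity component of $\operatorname{Aut}(L)$ is compact. The corresponding connected subgroup $G$ is closed and normal, with finite centre, and $GL$ has finite index in $\widehat G$.

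Suppose that $\Gamma\subset\Spin(d,1)$. The action of $\mathfrak g$ on $V$ integrates to a representation $\varrho$ of $\Spin(d,1)$. Then $\upsilon(\gamma)=\varrho(\gamma)^{-1}\chi(\gamma)$ is a representation with values in $L$, and it commutes with $\varrho$. So $\chi$ is of the form in Corollary \ref{cor}.1. Conversely, such a sum is admissible: take for $\widehat G$ the image of $\Spin(d,1)\times\overline{\upsilon(\Gamma)}$.

\section{The wave group of the flat Laplacian}

The first lemma is the usual form of Egorov's theorem for damped waves (compare \cite{Kl}).

\begin{lem}\label{egorov}
Up to a compact operator, $U(t)^*U(t)$ is a pseudodifferential operator of order zero with principal symbol $G_t^*G_t$.
\end{lem}

\begin{proof}
Put $W(t)=e^{itQ_0}U(t)$. Then $U^*U=W^*W$ and $W'=-iB(t)W$, where $B(t)=e^{itQ_0}Be^{-itQ_0}$. Let $G^0_t$ be the parallel transport of $\nabla^0$. By Egorov's theorem on vector bundles \cite{JS}, $-iB(t)$ has principal symbol $-(G_t^0)^{-1}\Theta(\varphi_tv)G^0_t$. The Dyson series of $W(t)$ converges in norm. Hence, modulo compact operators, $W(t)$ has the symbol which solves the corresponding ordinary differential equation. This solution is $(G^0_t)^{-1}G_t$, and $G^0_t$ is unitary.
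\end{proof}

Let $(e_j)$ be a family of unit eigenvectors of full density. Write $Qe_j=q_je_j$, with $q_j=\alpha_j+i\beta_j$. Let $\mathcal V_R$ be the span of the $e_j$ with $\alpha_j\le R$, and let $n_R=\dim\mathcal V_R$. In this section, $R\to\infty$ along a sequence for which $n_R\sim m\,c_XR^d$.

\begin{lem}\label{szego}
Fix $t$, and give each singular value of $U(t)|_{\mathcal V_R}$ the mass $m/n_R$. The resulting measures converge weakly to $\sum_is_i(t,\cdot)_*\PP$.
\end{lem}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto $\mathcal V_R$, and put $\Pi_0=1_{[0,R]}(Q_0)$. Let $(\phi_k)$ be an orthonormal eigenbasis of $Q_0$, with eigenvalues $\alpha^0_k$. Since $\mathcal V_R$ is $Q$-invariant and $B$ is bounded,
\[
\Tr\Pi(Q_0-R)=\sum_{\alpha_j\le R}(\alpha_j-R)+O(n_R)=\Tr\Pi_0(Q_0-R)+o(Rn_R).
\]
The second equality follows from \eqref{weyl} and full density. The number $\langle(\Pi-\Pi_0)\phi_k,\phi_k\rangle$ is non-positive for $\alpha_k^0\le R$ and non-negative otherwise. Hence
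\[
\sum_k|\alpha^0_k-R|\,\big|\langle(\Pi-\Pi_0)\phi_k,\phi_k\rangle\big|=o(Rn_R).
\]
Only $O(\eps n_R)$ indices satisfy $|\alpha_k^0-R|\le\eps R$. Therefore
\[
\|\Pi-\Pi_0\|_{HS}^2=\sum_k\big|\langle(\Pi-\Pi_0)\phi_k,\phi_k\rangle\big|=o(n_R).
\]
So, for every $k\ge1$, the traces of $(\Pi U^*U\Pi)^k$ and $(\Pi_0U^*U\Pi_0)^k$ differ by $o(n_R)$. By Lemma \ref{egorov} and the Szeg\H o limit theorem \cite{Gu}, the second trace, multiplied by $m/n_R$, tends to $\int\tr(G_t^*G_t)^k\,d\PP$. All the measures are supported in a fixed compact interval, so convergence of these moments suffices.
\end{proof}

The $\beta_j$ are bounded. After passing to a subsequence, $(m/n_R)\sum_{\alpha_j\le R}\delta_{\beta_j}$ converges weakly to a measure $\nu$ of mass $m$.

\begin{prop}\label{tight}
Suppose that $(e_j)$ is uniformly minimal. Then $\nu=\sum_i\delta_{\lambda_i}$, and $(\log s_i(t,\cdot)-\lambda_it)_{t\ge0}$ is tight for every $i$.
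\end{prop}

\begin{proof}
The coordinate functionals $e_j^*$ on $\mathcal V_R$ have norm at most a constant $\kappa$, and
\[
U(t)|_{\mathcal V_R}=\sum_je^{-itq_j}\,e_j\otimes e_j^*.
\]
Let $b\in\R$ and $t\ge0$. The terms with $\beta_j<b$ have total trace norm at most $\kappa n_Re^{tb}$. Each of the other terms has rank one. So the number of singular values greater than $s$ is at most $\#\{j:\alpha_j\le R,\ \beta_j\ge b\}+\kappa n_Re^{tb}/s$. We let $R\to\infty$, using Lemma \ref{szego}, and then take the limit from the right in $b$. This gives
\begin{equation}\label{weak}
\sum_{i=1}^m\PP\{s_i(t,\cdot)>s\}\le\nu((b,\infty))+\kappa m\,e^{tb}/s .
\end{equation}

Take $s=e^{tb'}$ with $b'>b$, let $t\to\infty$, and then let $b'\downarrow b$. We obtain
\[
\#\{i:\lambda_i>b\}\le\nu((b,\infty))\qquad\text{for every }b.
\]
On the other hand, the determinant of $U(t)|_{\mathcal V_R}$ has modulus $\exp(t\sum\beta_j)$, and its singular values are at least $\|U(-t)\|^{-1}$. By Lemma \ref{szego},
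\[
t\int\beta\,d\nu(\beta)=\sum_i\int\log s_i(t,\cdot)\,d\PP .
\]
Letting $t\to\infty$ shows that $\int\beta\,d\nu=\sum\lambda_i$. Thus $\nu$ and $\sum\delta_{\lambda_i}$ have the same mass and the same mean, and their tails are ordered. So they are equal.

Fix $i$, and let $k=\#\{j:\lambda_j>\lambda_i\}$. Apply \eqref{weak} with $b=\lambda_i$ and $s=e^{\lambda_it+K}$. The right-hand side is $k+\kappa me^{-K}$. The first $k$ terms on the left tend to $1$ as $t\to\infty$. Hence
\[
\limsup_{t\to\infty}\PP\{\log s_i(t,\cdot)-\lambda_it>K\}\le\kappa me^{-K}.
\]
We have $G_t(v)^{-1}=G_t(-\varphi_tv)$, and $v\mapsto-\varphi_tv$ preserves $\PP$. So $s_i$ and $1/s_{m+1-i}$ have the same distribution, and $\lambda_i=-\lambda_{m+1-i}$. This gives the same bound for the lower tail. Finally, the functions are uniformly bounded for $t$ in a bounded interval.
\end{proof}

\section{The singular values of the twist}

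Tightness concerns typical geodesics. We now turn it into an estimate for every element of $\Gamma$. We first need a gluing lemma of the type introduced by Abels, Margulis and Soifer \cite{AMS}.

\begin{lem}\label{glue}
Let $\tau$ be an irreducible representation of $\Gamma$. There are a finite set $S\subset\Gamma$ and $C>0$ such that, for all $\gamma,\gamma'\in\Gamma$, some $f\in S$ satisfies
\[
\|\tau(\gamma f\gamma')\|\ge C^{-1}\|\tau(\gamma)\|\,\|\tau(\gamma')\|,\qquad|\gamma f\gamma'|\ge|\gamma|+|\gamma'|-C .
\]
\end{lem}

\begin{proof}
Otherwise there are counterexamples $\gamma_n,\gamma_n'$ for $S=\{f:|f|\le n\}$ and $C=n$. We may assume that the normalized matrices $\tau(\gamma_n)$ and $\tau(\gamma_n')$ converge to non-zero matrices $a$ and $b$. We may also assume that $\gamma_n^{-1}o\to x$ and $\gamma_n'o\to y$ in $\wX\cup\partial\wX$. Then every $f\in\Gamma$ satisfies $a\tau(f)b=0$, or lies in $Z=\{f:fy=x\in\partial\wX\}$. The set $Z$ is empty or is a coset of a cyclic subgroup.

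Choose a finite set $S_0$ such that $\tau(S_0)$ spans the full matrix algebra. For every $g\in\Gamma$, some $f\in S_0$ has $a\tau(gf)b\ne0$. Hence $\Gamma=ZS_0^{-1}$. This is impossible, since $\Gamma$ is not virtually cyclic.
\end{proof}

\begin{lem}\label{insert}
Let $\tau$ be irreducible, with parallel transport $G^\tau_t$. If $F_t=\log\|G_t^\tau\|-\lambda t$ is tight, then $F(\gamma)=\log\|\tau(\gamma)\|-\lambda|\gamma|$ is bounded on $\Gamma$.
\end{lem}

\begin{proof}
Fix $\gamma_0\in\Gamma$ and put $t_0=|\gamma_0|$. All constants below are independent of $\gamma_0$, $s$ and $t$.

If $v\in\mathcal O_{R_0}(\gamma)$ and $|\gamma|=t+O(1)$, then $F_t(v)=F(\gamma)+O(1)$. Every vector of $SX$ has a lift in some $\mathcal O_{R_0}(\gamma)$ with $\big||\gamma|-t\big|\le R_0$. By tightness, there is therefore a constant $K$ such that the sets
\[
\mathcal G_t=\{\gamma:\ \big||\gamma|-t\big|\le R_0,\ |F(\gamma)|\le K\}
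\]
satisfy $\sum_{\gamma\in\mathcal G_t}w(\gamma)\ge1/2$ for all $t\ge0$.

Let $0\le s\le t-t_0$, $\gamma_1\in\mathcal G_s$ and $\gamma_2\in\mathcal G_{t-t_0-s}$. Two applications of Lemma \ref{glue}, together with \eqref{vol}, give an element $\gamma=\gamma_1f\gamma_0f'\gamma_2$ with
\[
|\gamma|=t+O(1),\qquad F(\gamma)=F(\gamma_0)+O(1),\qquad w(\gamma)\asymp w(\gamma_1)w(\gamma_0)w(\gamma_2).
\]
The points $\gamma_1fo$ and $\gamma_1f\gamma_0o$ lie within bounded distance of the points of $[o,\gamma o]$ at times $s$ and $s+t_0$. So the map $(\gamma_1,\gamma_2)\mapsto\gamma$ has bounded multiplicity. The projection to $SX$ of the disjoint union of the sets $\mathcal O_{R_0}(\gamma)$ also has bounded multiplicity. Its image lies in $A_t\cap\varphi_{-s}A$, where
\[
A_t=\{|F_t-F(\gamma_0)|\le C\},
\]
and $A$ is the projection of $\mathcal O_{R}(\gamma_0)$ for a constant $R$. We have $0<\PP(A)\le Cw(\gamma_0)$. Summing over $\gamma_1$ and $\gamma_2$ gives
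\[
\PP(A_t\cap\varphi_{-s}A)\ge c\,\PP(A),\qquad 0\le s\le t-t_0 .
\]
Average over $s$ and let $t\to\infty$. The averages of $1_A\circ\varphi_s$ converge to $\PP(A)$ in $L^1$, so $\liminf\PP(A_t)\ge c$. Choose $K'$ such that $\PP\{|F_t|>K'\}<c/2$ for all $t$. Then $A_t$ meets $\{|F_t|\le K'\}$ for large $t$. Hence $|F(\gamma_0)|\le K'+C$.
\end{proof}

\begin{prop}\label{rankone}
Under the hypotheses of Theorem \ref{dyn},
\begin{equation}\label{sing}
\log s_i(\chi(\gamma))=\lambda_i|\gamma|+O(1),\qquad\gamma\in\Gamma,\quad1\le i\le m .
\end{equation}
If all $\lambda_i$ vanish, then $\chi$ is unitarizable. Otherwise, the real Zariski closure $H$ of $\chi(\Gamma)$ acts on a negatively curved symmetric space $Y$, with compact kernel and with image containing $\Isom^0(Y)$. For $y_0\in Y$ and a suitable scaling of the metric,
\begin{equation}\label{rough}
d_Y(y_0,\chi(\gamma)y_0)=|\gamma|+O(1).
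\end{equation}
\end{prop}

\begin{proof}
The group $H$ is reductive, so $\Lambda^k\chi$ is semisimple. Let $\tau$ be an irreducible summand, with top Lyapunov exponent $\lambda_\tau$. Up to a bounded factor, $\|G^\tau_t\|$ is a product of $k$ of the $s_i(t,\cdot)$. So, with probability close to one, $\log\|G_t^\tau\|$ lies within bounded distance of one of the finitely many numbers $t(\lambda_{i_1}+\dots+\lambda_{i_k})$. Since $t^{-1}\log\|G^\tau_t\|\to\lambda_\tau$ almost everywhere, $\log\|G^\tau_t\|-\lambda_\tau t$ is tight. We apply Lemma \ref{insert} and take the maximum over $\tau$. This gives
\[
\log\|\Lambda^k\chi(\gamma)\|=(\lambda_1+\dots+\lambda_k)|\gamma|+O(1),
\]
and \eqref{sing} follows. If all $\lambda_i$ vanish, then $\chi(\Gamma)$ is bounded, and hence unitarizable.

Otherwise $\lambda_1=-\lambda_m>0$. Let $H^\circ$ be the Zariski identity component of $H$, and put $\Gamma^\circ=\chi^{-1}(H^\circ)$. By \eqref{sing}, applied to the powers of $\gamma$, the eigenvalues of $\chi(\gamma)$ have moduli $e^{\lambda_il(\gamma)}$. Let $J(\gamma)$ be the Jordan projection of $\chi(\gamma)$ in $H^\circ$. Then $J(\gamma)/l(\gamma)$ takes finitely many values on $\Gamma^\circ\setminus\{e\}$.

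Let $\psi\colon H^\circ\to\R^\times$ be a rational character, and put $z=\log|\psi\circ\chi|$. Then $z(\gamma)/l(\gamma)$ also takes finitely many values. Let $\eta\ne e$ be a commutator in $\Gamma^\circ$. No element of $\Gamma$ maps one fixed point of $\eta$ to the other, so $l(\gamma\eta^n)\to\infty$. Since $z(\gamma\eta^n)=z(\gamma)$, we get $z=0$. By Zariski density $\psi$ is trivial. So $H^\circ$ has compact centre.

By Benoist's theorem \cite{Be}, the rays through the Jordan projections of a Zariski dense subgroup of a semisimple group are dense in a cone with non-empty interior. Here there are finitely many rays, and $H$ is not compact. So $H$ has real rank one. Let $Y$ be its symmetric space. The Cartan decomposition gives $\log\|h\|=c\,d_Y(y_0,hy_0)+O(1)$ for $h\in H$, with $c>0$. We scale the metric so that $c=\lambda_1$.
\end{proof}

\section{Rigidity of the metric}

In this section we assume the second alternative of Proposition \ref{rankone}. By \eqref{rough}, $\Gamma$ acts convex cocompactly on $Y$, with the same translation lengths as on $\wX$. We show that the limit set $\Lambda$ is all of $\partial Y$. For quasi-Fuchsian surface groups, a statement of this kind is due to Fricker and Furman \cite{FF}. We gain regularity by comparing temporal distances. This is in the spirit of the matching functions of Gogolev and Rodriguez Hertz \cite{GRH}.

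By \cite{Bo}, two convex cocompact actions with the same translation lengths have conjugate geodesic flows. So there is an equivariant homeomorphism $\Phi$ from $S\wX$ onto the set of vectors of $SY$ with both ends in $\Lambda$, and it commutes with the flows. It preserves strong stable and unstable leaves, and hence temporal distances.

Write $SY=G/M$ with $G=\Isom^0(Y)$, so that the flow is $gM\mapsto ga_tM$. The unstable leaf of $gM$ is $gNM$. The Lie algebra of $N$ is $\mathfrak n_1\oplus\mathfrak n_2$, where $\mathfrak n_2=[\mathfrak n_1,\mathfrak n_1]$ is central and may be zero. We scale $X$ and $Y$ by a common factor, so that $n\mapsto a_{-t}na_t$ acts on $\mathfrak n_j$ by $e^{jt}$.

For $\Phi(p)=gM$, define $h_p\colon W^u(p)\to\mathfrak n_1$ by
\[
\Phi(u)=g\exp\big(h_p(u)+\zeta\big)M,\qquad\zeta\in\mathfrak n_2 .
\]
Another choice of $g$ changes $h_p$ by an isometry of $\mathfrak n_1$. Along the orbit of $p$ we use the representatives $ga_t$. Then
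\begin{equation}\label{scale}
h_{\varphi_tp}\circ\varphi_t=e^th_p .
\end{equation}
By compactness of $X$, both $h_p(u)$ and $\zeta$ are bounded for $u\in W^u_\delta(p)$, uniformly in $p$. We define $\bar h_p\colon W^s(p)\to\bar{\mathfrak n}_1$ in the same way. The Wronskian of $Y$ pairs $\mathfrak n_1$ and $\bar{\mathfrak n}_1$ non-degenerately, since both have the same image under $d\pi$.

Let $u\in W^u_\delta(p)$ and $v\in W^s_\delta(\varphi_{-2t}p)$. The points $u_t=\varphi_{-t}u$ and $v_t=\varphi_tv$ lie on the leaves through $\varphi_{-t}p$. We compute $T(u_t,v_t)$ by Lemma \ref{temp}, on both $\wX$ and $Y$. For large $t$ this gives
\begin{equation}\label{key}
\omega(\log u_t,\log v_t)=e^{-2t}\omega\big(h_p(u),\bar h_{\varphi_{-2t}p}(v)\big)+O\big(r_t^{2+\alpha}+e^{-(2+\alpha)t}\big).
\end{equation}

\begin{lem}\label{span}
There is $c>0$ such that $\sup_{W^u_\delta(p)}|\phi\circ h_p|\ge c$ for all $p$ and all linear forms $\phi$ of norm one. The same holds for $\bar h_p$.
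\end{lem}

\begin{proof}
Suppose that $\phi\circ h_p$ vanishes on $W^u(p)$. Then $\Lambda$ lies in a proper algebraic subset of $\partial Y$. But the Zariski closure of $\Lambda$ is invariant under $H$, which acts transitively on $\partial Y$. So $\phi\circ h_p\not\equiv0$. By continuity and compactness, the assertion holds with some large radius in place of $\delta$. By \eqref{scale}, it then holds for $\delta$.
\end{proof}

\begin{lem}\label{rate}
We have $\theta\ge1$.
\end{lem}

\begin{proof}
Given a large $t$, choose $p$ and a unit vector $e'\in E^s(\varphi_{-2t}p)$ with $|D\varphi_{2t}e'|=r_{2t}\ge e^{-2\theta t}$. Choose a unit vector $e\in E^u(p)$ with $|\omega(e,D\varphi_{2t}e')|\ge ce^{-2\theta t}$. Put $u=\exp(se)$ and $v=\exp(se')$, where $s=e^{-3\eps t}$. By \eqref{Ck} and the invariance of $\omega$,
\[
|\omega(\log u_t,\log v_t)|\ge cs^2e^{-2\theta t}-Cs^3e^{-2(\theta-\eps)t}\ge\tfrac c2e^{-(2\theta+6\eps)t}.
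\]
For small $\eps$, the error $r_t^{2+\alpha}$ in \eqref{key} is of smaller order. Hence $e^{-(2\theta+6\eps)t}=O(e^{-2t})$. Now let $\eps\to0$.
\end{proof}

\begin{lem}\label{open}
There is $c_0>0$ such that, for every $p$, the set $h_p(W^u_\delta(p))$ contains the closed ball of radius $c_0$ about $0$ in $\mathfrak n_1$.
\end{lem}

\begin{proof}
We first show that $h_p$ is of class $C^2$. By Lemma \ref{span}, there are points $v\in W^s_\delta(\varphi_{-2t}p)$ whose images under $\bar h_{\varphi_{-2t}p}$ form a basis of $\bar{\mathfrak n}_1$ with uniformly bounded dual basis. We insert these points in \eqref{key} and solve for $h_p(u)$. By Lemma \ref{rate}, for small $\eps$ we obtain
\[
h_p\circ\exp=L_t\circ(e^tf_t)+O(e^{-\alpha t/2}),
\]
where $L_t$ is linear and $\|L_t\|\le Ce^{\eps t}$. By \eqref{Ck}, the map $H_t=L_t\circ(e^tf_t)$ has $C^3$-norm $O(e^{2\eps t})$. Interpolation between $C^0$ and $C^3$ gives
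\[
\|H_{n+1}-H_n\|_{C^2}\le Ce^{-\alpha n/6+4\eps n/3}.
\]
This is summable for small $\eps$. So $h_p$ is $C^2$ on $W^u_\delta(p)$, with norm bounded independently of $p$.

Let $\phi$ be a linear form of norm one, and put $\eta=\|\phi\circ Dh_p(p)\|$. By Lemma \ref{span}, \eqref{scale} and Taylor's formula,
\[
c\le\sup_{W^u_\delta(\varphi_tp)}|\phi\circ h_{\varphi_tp}|\le Ce^t(\eta r_t+r_t^2).
\]
By Lemma \ref{rate} we can fix $t$ with $Ce^tr_t^2\le c/2$. Then $\eta$ is bounded below, independently of $p$ and $\phi$. So $Dh_p(p)$ is uniformly surjective, and the implicit function theorem applies.
\end{proof}

\begin{prop}\label{full}
We have $\Lambda=\partial Y$.
\end{prop}

\begin{proof}
Fix $p$, with $\Phi(p)=gM$, and let $\Lambda_0=\{n\in N:gnM\in\Phi(W^u(p))\}$. This is a closed set containing the identity. It corresponds to $\Lambda$ when $N$ is identified with the complement of a point in $\partial Y$.

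Let $n\in\Lambda_0$ correspond to $q\in W^u(p)$, and let $\xi\in\mathfrak n_1$ with $|\xi|=c_0e^{-t}$. Apply Lemma \ref{open} at $\varphi_tq$ and flow back. We find $\zeta\in\mathfrak n_2$ such that
\[
n\exp(\xi+\zeta)\in\Lambda_0,\qquad|\zeta|\le C|\xi|^2 .
\]
Now do this $k$ times in succession, with $\xi/k$ in place of $\xi$. Since $\mathfrak n_2$ is central, we get $n\exp(\xi+\zeta_k)\in\Lambda_0$ with $|\zeta_k|\le C|\xi|^2/k$. Hence $n\exp\xi\in\Lambda_0$. The set $\exp\mathfrak n_1$ generates $N$, so $\Lambda_0=N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dyn}]
Suppose that $\chi$ is not unitarizable. By Propositions \ref{rankone} and \ref{full}, $\Gamma\backslash Y$ is a closed negatively curved locally symmetric manifold with the same marked length spectrum as $X$. In this situation the identification of the fundamental groups is induced by an isometry. For $d=2$ this is the theorem of Otal \cite{Ot} and Croke \cite{Cr}. For $d\ge3$ it is the theorem of Hamenst\"adt \cite{Ha}, which builds on \cite{BCG}. So we may identify $\wX$ with $Y$ equivariantly. The group $\widehat G=\{(h|_Y,h):h\in H\}$ shows that $\chi$ is admissible.
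\end{proof}

\section{Riesz bases for admissible twists}

\begin{prop}\label{riesz}
If $X$ is locally symmetric and $\chi$ is admissible, then (b) holds.
\end{prop}

\begin{proof}
We use the notation of Subsection \ref{adm}. Let $\varrho\colon\widehat G\to\GL(V)$ be the second projection. Let $\widehat K$ be the stabilizer of $o$, and put $K=G\cap\widehat K$. Give $V$ a $\widehat K$-invariant inner product. To a section $F$ we associate the function $g\mapsto\varrho(g)^{-1}F(go)$. This gives an isomorphism
\[
L^2(X,E_\chi)\cong\big(L^2(\Gamma\backslash\widehat G)\otimes V\big)^{\widehat K}.
\]
Under it, $\D=-(\mathsf R\otimes\varrho)(\Omega)$, where $\mathsf R$ is the right regular representation and $\Omega$ is the Casimir element of $\mathfrak g$.

The operator $-\mathsf R(\Omega)\otimes1$ is a Bochner Laplacian plus a Hermitian endomorphism, and it commutes with $\D$. Its eigenspaces $\mathcal E_a$ are finite-dimensional, mutually orthogonal and $\D$-invariant. We claim that, for large $a$, the operator $\D|_{\mathcal E_a}$ is diagonalizable, with a bounded number of eigenvalues and with uniformly bounded eigenprojections. The claim implies (b). Indeed, take an orthonormal basis of each eigenspace of $\D|_{\mathcal E_a}$ for large $a$, and any basis of root vectors in the finitely many remaining $\mathcal E_a$.

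The space $L^2(\Gamma\backslash\widehat G)$ is an orthogonal sum of irreducible representations $\pi$ of $G$. This holds because $\Gamma$ is cocompact, $L$ is compact and commutes with $G$, and $GL$ has finite index. The space $\mathcal E_a$ is an invariant subspace of the orthogonal sum of the spaces $(\pi\otimes V)^K$ with $\pi(\Omega)=-a$.

Let $P=MAN$ be a minimal parabolic subgroup of $G$. Let $H_0$ be the positive unit vector in the Lie algebra of $A$, and let $\rho$ be the value at $H_0$ of the half sum of the positive roots. By the subrepresentation theorem \cite[Theorem 8.37]{Kn}, $\pi$ embeds infinitesimally in a principal series $I_{\sigma,z}$, with $\sigma\in\widehat M$ and $z\in\mathbb C$. If $(\pi\otimes V)^K\neq0$, then $\sigma$ occurs in $V^*|_M$, so it lies in a fixed finite set. Moreover $-a=z^2-\rho^2+c_\sigma$, with $c_\sigma$ real. For large $a$ we therefore have $z=iy$ with $y$ real and $|y|$ large, and only a bounded number of pairs $(\sigma,y)$ occur. Then $I_{\sigma,iy}$ is unitary, and $\pi$ is unitarily equivalent to a subrepresentation of it. So it suffices to treat $(I_{\sigma,iy}\otimes V)^K$.

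The representation $I_{\sigma,iy}\otimes V$ is induced from $(\sigma\otimes e^{iy})\otimes\varrho|_P$. Evaluation at the identity maps its $K$-invariants isometrically onto $(V_\sigma\otimes V)^M$. For a suitable basis $(N_k)$ of the Lie algebra of $N$,
\[
\Omega\equiv H_0^2-2\rho H_0+\sum_kN_k^2\pmod{U(\mathfrak g)\mathfrak k}.
\]
After evaluation at the identity, $H_0$ acts by $iy+\rho+\varrho(H_0)$, and $N_k$ acts by $\varrho(N_k)$. Hence $\D$ acts on $(V_\sigma\otimes V)^M$ by the matrix
\begin{equation}\label{matrix}
\rho^2-\big(iy+\varrho(H_0)\big)^2-\sum_k\varrho(N_k)^2 .
\end{equation}
The matrix $\varrho(H_0)$ is diagonalizable with real eigenvalues $j$, and the last term strictly raises these weights. So \eqref{matrix} is block triangular. Its diagonal blocks are the scalars $\rho^2-(iy+j)^2$, which are distinct for $y\ne0$. It is therefore diagonalizable. It also equals
\[
\rho^2+y^2-2iy\big(\varrho(H_0)+O(|y|^{-1})\big).
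\]
So its eigenprojections converge to those of $\varrho(H_0)$ as $|y|\to\infty$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\chi$ is unitarizable, then $\D$ is self-adjoint for a flat Hermitian metric. Together with Proposition \ref{riesz}, this shows that (a) implies (b). A basis of root vectors contains a basis of each root space, so (b) implies (c). A normalized Schauder basis is uniformly minimal, so (c) implies (d). Finally, (d) implies (a) by Proposition \ref{tight} and Theorem \ref{dyn}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Subsection \ref{adm}, the twists in part 1 are exactly those which satisfy (a). So part 1 follows from (b).

Suppose that both alternatives in part 2 fail. By the uniform boundedness principle, $\sup_\mu\|P_\mu\|<\infty$. Orthonormal bases of the eigenspaces then form a uniformly minimal family of full density. This contradicts Theorem \ref{main}.

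If $\D$ is similar to a self-adjoint operator, then (d) holds and all $\beta_j$ vanish. By Proposition \ref{tight}, all $\lambda_i$ vanish. By Proposition \ref{rankone}, $\chi$ is unitarizable. The converse was noted above.
\end{proof}

\noindent\textbf{Remark:} The implication from (d) to (a) also holds for the twisted Bochner Laplacian on $E_0\otimes E_\chi$ plus any endomorphism, where $E_0$ is a Hermitian bundle with a unitary connection. Indeed, the parallel transport of $E_0$ only changes the multiplicities of the singular values in Section 3. In particular, this implication holds for all the operators $A^\sharp_\chi(\sigma)$ in the determinant formulas of \cite{Sp2}.

\end{document}
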